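# Central L-values: all even eigenforms of level one, and almost all even newforms of prime power level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L(1/2,f)\neq0$ for every cuspidal Hecke eigenform of level one and weight divisible by 4. More generally, this holds for every newform of level $3^\nu$ with trivial character and root number $+1$. At any fixed level, the number of exceptions in each weight is bounded. At level $p^\nu$, with $p$ and the weight fixed, it is $O(p^{\nu/2})$. This gives the conjectured proportion of non-vanishing in both families. The proofs are $p$-adic.

## 1. Introduction

Let $\mathcal N_k(q)$ be the set of newforms of even weight $k\ge2$ on $\Gamma_0(q)$, with $L$-functions centred at $1/2$. Call $f$ *even* or *odd* according as its root number $\epsilon_f$ is $+1$ or $-1$. Odd forms vanish at the centre. For large $kq$ there are $\asymp k\varphi(q)$ newforms, and asymptotically half are even [Ma]. Put
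$$\mathcal Z_k(q)=\{f\in\mathcal N_k(q):\ \epsilon_f=1,\ L(1/2,f)=0\}.$$
It is conjectured that $\mathcal Z_k(q)$ has density zero (see [Br], [ILS]), and that $\mathcal Z_k(1)$ is empty. To my knowledge, the best previous results are as follows.

- Iwaniec and Sarnak [IS] proved non-vanishing for half of the even forms of large squarefree level. They obtained the same proportion in level one on average over the weight.
- For level $p^\nu$, Balkanova and Frolenkov [BF1], improving on Rouymi [Ro], proved non-vanishing for a quarter of all newforms, counted with harmonic weights. This is half of the conjectured proportion.
- In level one and a single large weight, Luo [Lu] obtained a positive proportion, and Balkanova and Frolenkov [BF2] obtained $1/5$. Conrey and Farmer [CF] showed that Maeda's conjecture implies $\mathcal Z_k(1)=\emptyset$.
- Under GRH, one has $9/16$ of the even forms of squarefree level [ILS], and $69.8\%$ after averaging over the level [CLM].

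We prove the following unconditionally.

**Theorem A.** $\mathcal Z_k(3^\nu)=\emptyset$ for all $k$ and all $\nu\ge0$. In particular, $L(1/2,f)\ne0$ for every cuspidal eigenform on $\mathrm{SL}_2(\mathbb Z)$ of weight divisible by 4.

**Theorem B.** For every $q\ge1$ there is a constant $C(q)$ such that $|\mathcal Z_k(q)|\le C(q)$ for all $k$.

**Theorem C.** Let $p$ be any prime and let $p\nmid N$. For all $k$ and $\nu$,
$$|\mathcal Z_k(Np^\nu)|\ll_{N,p}k\,p^{\nu/2}.$$

Thus, for fixed $N$ and $p$, the proportion of $f\in\mathcal N_k(Np^\nu)$ with $L(1/2,f)\neq0$ tends to the conjectured value $1/2$ as $k+\nu\to\infty$.

The method gives no archimedean lower bound for $L(1/2,f)$, so it does not bear on Landau–Siegel zeros. It also does not treat the limit $p\to\infty$.

**Method.** Each newform defines a class in $H^1$ of the diagonal torus with coefficients in completed cohomology. This class is always nonzero, and the Weyl element acts on it by $\epsilon_f$. A functional $\mathbf e$, independent of $f$, sends it to a nonzero multiple of $L(1/2,f)$. The even part of $H^1$ generically has rank one over the Hecke algebra, so non-vanishing becomes a Zariski open condition.

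For $p=3$ and tame level one, we check this condition modulo 3, which proves Theorem A. For any $p$, each $p$-adic family that matters contains many forms of large weight and level prime to $p$. This allows an induction on the number of primes dividing the level.

**Credit.** The use of $\{0,\infty\}$ as a $\mathrm{diag}(p,1)$-invariant functional on completed cohomology comes from Emerton [E1] and Colmez–Wang [CW]. Our splitting by the Weyl element was suggested by the local sign decomposition of Burungale–Kobayashi–Nakamura–Ota [BKNO]. Counting forms through torsion Iwasawa modules follows Harris [Ha], Calegari–Emerton [CE] and Fu [Fu]. The change of prime is in the spirit of Khare and Wintenberger's proof of Serre's conjecture.

## 2. Representations of $\mathrm{PGL}_2(\mathbb Q_p)$

Let $G=\mathrm{PGL}_2(\mathbb Q_p)$ and $K=\mathrm{PGL}_2(\mathbb Z_p)$. Let $K_n$ be the principal congruence subgroups, $B$ the upper Borel subgroup, and $J$ the upper pro-$p$ Iwahori subgroup. Write
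$$d(a)=\begin{pmatrix}a&0\\0&1\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad w_q=\begin{pmatrix}0&-1\\q&0\end{pmatrix},$$
and let $\bar u(x)$ be the transpose of $u(x)$. Put
$$t=d(p),\quad w=w_1,\quad T=d(\mathbb Q_p^\times),\quad T_0=d(\mathbb Z_p^\times),\quad U_0=u(\mathbb Z_p).$$
Let $G^+$ be the image of $\mathrm{SL}_2(\mathbb Q_p)$. Then $G/G^+$ is a finite group of exponent 2.

Let $\Xi_0$ be the dense subgroup of $T_0$ generated by its torsion and by $\gamma=d(1+2p)$. Put $\Xi=\langle t\rangle\times\Xi_0$. We use the ordinary homology and cohomology of this finitely generated abelian group.

Coefficients lie in a sufficiently large finite extension $E/\mathbb Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. When studying an individual newform we extend scalars without comment. Put $\Lambda=\mathcal O[[K]]$ and $V_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$.

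For $n\ge2$ the group $K_n$ is uniform, with basis $g_1=\bar u(p^n)$, $g_2=d(\exp p^n)$, $g_3=u(p^n)$. By [DDMS, Ch. 7], $\mathcal O[[K_n]]$ is a noetherian domain whose elements are power series in ordered monomials in the $g_i-1$. Moreover
$$\operatorname{gr}\mathbb F[[K_n]]=\mathbb F[X_1,X_2,X_3],\qquad X_i=\operatorname{gr}(g_i-1).\tag{1}$$

A *Banach representation* $\Pi$ always means an admissible unitary one. We write $\Pi^\circ$ for its unit ball and $\bar\Pi=\Pi^\circ/\varpi$. The dual $M(\Pi)=\mathrm{Hom}(\Pi^\circ,\mathcal O)$ is a compact, finitely generated $\Lambda$-module.

For a unitary or $\mathbb F$-valued character $\delta$ of $\mathbb Q_p^\times$, let $I(\delta)$ be the space of continuous functions on $G$ with $F(u(x)d(a)g)=\delta(a)F(g)$. It is irreducible unless $\delta^2=1$. In that case it has the subrepresentation $\delta=\delta\circ\det$ and the irreducible quotient $\mathrm{St}\otimes\delta$. An absolutely irreducible Banach representation is *ordinary* if it is a constituent of some $I(\delta)$. Put $\omega(a)=a|a|\bmod p$.

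We use four known results, all valid for every $p$.

**(F1)** (Paškūnas–Tung [PT, Theorems 1.1, 1.3].) Let $\Pi$ be a Banach representation and $M=M(\Pi)$. There is a finite product $R$ of complete noetherian local $\mathcal O$-algebras with finite residue fields, acting continuously and functorially on all subquotients of $\Pi^r$ and $M^r$. The ring $\mathrm{End}_G(M)$ is finite over $R$. Every subquotient of $M$ killed by the Jacobson radical of $R$ has finite length.

Here $R$ is the product of the pseudodeformation rings of the finitely many blocks meeting $M$. By admissibility, $M$ corresponds to a finitely generated module over the block algebras, and these are finite over $R$.

**(F2)** ([PT, §§1, 6].) Suppose $R$ acts through a character $x$ on an absolutely irreducible non-ordinary $\Pi_0$. Then every Banach representation of finite length in these blocks on which $R$ acts through $x$ is a direct sum of copies of $\Pi_0$.

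Indeed, $x$ is the trace of an absolutely irreducible Galois representation. The corresponding category is anti-equivalent to the category of finite length modules over its deformation ring with fixed determinant, which is the completion of $R[1/p]$ at $x$.

**(F3)** (Colmez–Dospinescu–Paškūnas [CDP, Theorem 1.9].) If $\Pi$ is absolutely irreducible and non-ordinary, then $\bar\Pi^{ss}$ is either irreducible supersingular or of the form $I(\eta)^{ss}\oplus I(\eta^{-1}\omega)^{ss}$.

**(F4)** (Colmez [Co], with [CC] and [CDP]; see the introduction of [CW].) For such $\Pi$, the module $M(\Pi)^{t=1}[1/p]$ is the local Iwasawa cohomology $H^1_{\rm Iw}$ of an absolutely irreducible two-dimensional Galois representation. In particular it is free of rank two over $\mathcal O[[T_0]][1/p]$. Likewise, for a supersingular mod $p$ representation $\pi$, the module $(\pi^\vee)^{t=1}$ is finitely generated over $\mathbb F[[T_0]]$, by [Be, Théorème 2.2.1] and [CC].

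We also need a form of Mautner's phenomenon.

**Lemma 1.**

(a) A $t$-fixed vector in a smooth or Banach representation is fixed by $G^+$.

(b) Let $\Pi$ be a Banach representation and $\psi\in\Pi^{T_0}$. If $\phi=(t-1)\psi$ is locally algebraic, then so is $\psi$.

*Proof.* We use the identity $(u(x)-1)t^{-j}=t^{-j}(u(p^jx)-1)$.

(a) If $t\psi=\psi$, then $(u(x)-1)\psi=t^{-j}(u(p^jx)-1)\psi\to0$ as $j\to\infty$. The same argument with $t^{j}$ applies to $\bar u(x)$.

(b) Choose $n\ge2$ and $r$ such that $(u(x)-1)^r$ and $(\bar u(x)-1)^r$ kill $\phi$ for all $x\in p^n\mathbb Z_p$. We have
$$\psi=t^{-m}\psi+\sum_{j=1}^mt^{-j}\phi=t^m\psi-\sum_{j=0}^{m-1}t^j\phi.\tag{2}$$
The first expression gives
$$(g_3-1)^r\psi=t^{-m}\bigl(u(p^{n+m})-1\bigr)^r\psi\longrightarrow0.$$
So $(g_3-1)^r\psi=0$. The second expression gives $(g_1-1)^r\psi=0$, and $(g_2-1)\psi=0$ by hypothesis.

By (1) and Nakayama's lemma, $\mathcal O[[K_n]]\psi$ is finitely generated over $\mathcal O$. It therefore spans a finite-dimensional continuous representation generated by a vector of weight zero. On an open subgroup, such a representation is a sum of $V_k$'s. ∎

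By (a) and admissibility, $\bar\Pi^{t=1}$ is finite. Hence $M(\Pi)/(t-1)$ is finitely generated over $\mathcal O$, and so is $H_0(\Xi,M(\Pi))$. Torsion-free compact $\mathcal O$-modules are projective, so the universal coefficient theorem gives
$$H^1(\Xi,\Pi)=\mathrm{Hom}_{\rm cts}\bigl(H_1(\Xi,M(\Pi)),E\bigr).\tag{3}$$

Finally, the difference operator is surjective on $C^\infty(\mathbb Z_p,\mathbb F)$, and its kernel consists of the constants. Taking cohomology first for $\langle t\rangle$ and then for $\Xi_0$ gives
$$H^i\bigl(\Xi,C_c^\infty(T,\mathbb F)\bigr)=\begin{cases}\mathbb F&i=1,\\0&i\ne1.\end{cases}\tag{4}$$
A generator is the cocycle that vanishes on $\Xi_0$ and sends $t$ to $1_{T_0}$.

## 3. Completed modular symbols

Fix $N$ prime to $p$. Let $\Gamma\subset G$ be the image of the group of matrices in $\mathrm{GL}_2(\mathbb Z[1/p])$ whose lower left entry is divisible by $N$. Then $G=\Gamma K_0(p^\nu)$ for every $\nu$, where $K_0(p^\nu)\subset K$ is the subgroup that is upper triangular modulo $p^\nu$.

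Let $\Delta=\mathrm{Div}^0\mathbb P^1(\mathbb Q)$. For $C=E,\mathcal O$ or $\mathbb F$, let $\mathrm{Symb}_N(C)$ be the space of functions $\phi:\Delta\times G\to C$ that are additive in the first variable, continuous in the second, and satisfy
$$\phi(\alpha D,\alpha g)=\phi(D,g)\qquad(\alpha\in\Gamma).$$
The group $G$ acts by right translation. By Manin's lemma, $\Delta$ is finitely generated over $\mathbb Z[\Gamma\cap K]$. So $\mathrm{Symb}_N(E)$ is a closed $K$-subrepresentation of a finite sum of copies of the continuous functions on $K$. It is therefore a Banach representation, with unit ball $\mathrm{Symb}_N(\mathcal O)$.

The Hecke operators at primes $\ell\nmid Np$ and the involution $W\phi(D,g)=\phi(w_ND,w_Ng)$ commute with each other and with $G$. Let $\mathcal S$ be the *new subspace*. It consists of those $\phi$ for which $\phi$ and $W\phi$ have trace zero to level $N/\ell$, for every prime $\ell\mid N$. Put $M=M(\mathcal S)$.

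Fix embeddings of $\bar{\mathbb Q}$ into $\mathbb C$ and $\bar{\mathbb Q}_p$. Locally algebraic vectors of $\mathcal S$ are classical modular symbols. Eichler–Shimura theory and newform theory give (see [AS], [E2, §7.4])
$$\mathcal S^{\rm alg}\otimes\bar{\mathbb Q}_p=\mathrm{Eis}\oplus\bigoplus_{k,\nu}\ \bigoplus_{f\in\mathcal N_k(Np^\nu)}\pi_f\otimes V_k.\tag{5}$$
Here $\pi_f$ is the local component of $f$ at $p$. Each $f$ occurs once, because $d(-1)\in\Gamma$ selects one sign of complex conjugation. The space $\mathrm{Eis}$ consists of the locally algebraic boundary symbols, and $\dim\mathrm{Hom}_K(V_k,\mathrm{Eis})$ is bounded independently of $k$. The Hecke eigenvalues of $f$ occur in no other summand.

Let $A$ be the algebra of endomorphisms of $\mathcal S^\circ$ generated by $R$, the Hecke operators and $W$. It is commutative, and finite over $R$ by (F1). It acts on $\pi_f\otimes V_k$ through a character $x_f$. Let $\Pi_f=\mathcal S[x_f]$ be the eigenspace. Then $\Pi_f^{\rm alg}=\pi_f\otimes V_k$.

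**Lemma 2.** For $f\in\mathcal N_k(Np^\nu)$, one of the following holds.

(i) $\Pi_f$ is absolutely irreducible and non-ordinary.

(ii) $\pi_f\otimes V_k$ is the space of locally algebraic vectors in the infinite-dimensional constituent of some $I(\delta)$. Here $\delta(a)=a^{1-k/2}\chi(a)$ with $\chi$ smooth, and $\chi$ is unramified if $\nu=0$.

*Proof.* By (F1), $\Pi_f$ has finite length. So $\pi_f\otimes V_k$ embeds in one of its constituents $\Pi_0$, which we may assume absolutely irreducible.

If $\Pi_0$ is non-ordinary, then $\Pi_f\cong\Pi_0^m$ by (F2). Comparing locally algebraic vectors gives $m=1$.

Otherwise we use the standard description of $I(\delta)^{\rm alg}$. It vanishes unless $\delta(a)=a^{-j}\chi(a)$ with $j\ge0$ and $\chi$ smooth. In that case it is $V_{2j+2}$ tensored with the smooth induction of $\chi$. Since $\chi(p)$ has valuation $j\ge0$, that induction is irreducible unless $\delta^2=1$. If $\delta^2=1$, the locally algebraic vectors of $\mathrm{St}\otimes\delta$ form the smooth twisted Steinberg representation. This gives (ii). ∎

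In case (ii) we call $f$ *ordinary*. Let $\mathbf U=\sum_{i=0}^{p-1}u(i)t$. It acts on $U_0$-fixed vectors and commutes there with $T_0$. Call $\phi\in\mathcal S^{U_0}$ an *ordinary vector of type $\delta$* if $T_0$ acts on it by $\delta^{-1}$ and $\mathbf U$ acts on it by a unit.

Let $F_\delta\in I(\delta)$ be supported on $BwU_0$ and equal to 1 on $wU_0$. It is $U_0$-fixed, $T_0$ acts on it by $\delta^{-1}$, and $\mathbf UF_\delta=\delta(p)^{-1}F_\delta$. For $\delta$ as in (ii) it is locally algebraic. So if $f$ is ordinary, $\pi_f\otimes V_k$ contains a nonzero ordinary vector of type $\delta$.

For $r\ge2$, the Iwahori factorization shows that $\mathbf U$ maps vectors fixed by $J\cap K_0(p^r)$ to vectors fixed by $J\cap K_0(p^{r-1})$. Consequently:
$$\text{if }v\text{ is smooth and fixed by }B\cap J,\text{ then }\mathbf U^mv\text{ is }J\text{-fixed for large }m.\tag{6}$$

**Lemma 3** (Hida's bound). Let $O$ be the span of finitely many ordinary vectors of type $\delta$. Then the reduction of $O\cap\mathcal S^\circ$ lies in $\bar{\mathcal S}^J$, so $\dim O\le\dim\bar{\mathcal S}^J$. In particular, the number of ordinary $f\in\mathcal N_k(N)$ is bounded independently of $k$.

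*Proof.* The reduction is fixed by the pro-$p$ group $B\cap J$, and $\mathbf U$ is invertible on it. Apply (6). For the last assertion, note that $\delta|_{\mathbb Z_p^\times}$ depends only on $k$ when $\nu=0$. ∎

## 4. The class of a newform

Define $e(\phi)=\phi((\infty)-(0),1)$. Let $\iota=w_NW$, where $w_N$ acts as an element of $G$. Then $\iota$ is an involution that commutes with $A$ and conjugates each element of $T$ to its inverse. The definitions give
$$e(t\phi)=e(\phi),\qquad e(\iota\phi)=-e(\phi).$$

The involution acts on $H^1(\Xi,\mathcal S)$ by $(\iota c)(\xi)=\iota\,c(\xi^{-1})$. The formula
$$\mathbf e(c)=e(c(t))$$
defines a functional on $H^1(\Xi,\mathcal S)$. Since $c(t^{-1})=-t^{-1}c(t)$, it satisfies $\mathbf e(\iota c)=\mathbf e(c)$.

For a $T_0$-fixed vector $\phi$, let $[\phi]$ be the class of the cocycle that vanishes on $\Xi_0$ and sends $t$ to $\phi$. Then
$$[t\phi]=[\phi],\qquad\iota[\phi]=-[\iota\phi],\qquad\mathbf e([\phi])=e(\phi).\tag{7}$$
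All of this also makes sense over $\mathcal O$ and $\mathbb F$.

For $f\in\mathcal N_k(Np^\nu)$, let $\phi_f\in\pi_f\otimes V_k$ be the tensor product of a newvector and a vector $v_0\in V_k$ of weight zero. Put $c_f=[\phi_f]$.

**Proposition 4.**

(a) $\mathbf e(c_f)\ne0$ if and only if $L(1/2,f)\ne0$.

(b) $\iota c_f=\epsilon_fc_f$.

(c) $c_f\neq0$ in $H^1(\Xi,\mathcal S)$, and hence also in $H^1(\Xi,\Pi_f)$.

*Proof.* Let $\Phi\in\mathrm{Hom}(\Delta,V_k^*)$ be the classical symbol $\Phi(D)(P)=\int_Df(z)P(z)\,dz$, symmetrized under $d(-1)$ and divided by a period. Up to a scalar,
$$\phi_f(D,g)=\Phi(D)(gv_0)\qquad(g\in K_0(p^\nu)).$$
Both $(\infty)-(0)$ and $v_0$ are fixed by $d(-1)$. Hence $e(\phi_f)$ is a nonzero multiple of $\int_0^{i\infty}f(z)z^{k/2-1}dz$. This proves (a).

Put $q=Np^\nu$. The Fricke eigenvalue of $f$ is $\eta_f=(-1)^{k/2}\epsilon_f$, and $w_qv_0=(-1)^{k/2-1}v_0$. Since $w_q=t^{-\nu}w_N$ and $t\in\Gamma$, we have for $g\in K_0(p^\nu)$
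$$(t^{-\nu}\iota\phi_f)(D,g)=\phi_f(w_qD,w_qgw_q)=\eta_f\,\Phi(D)(gw_qv_0)=-\epsilon_f\phi_f(D,g).$$
Now (7) gives (b).

Suppose $c_f=0$. Then $\phi_f=(t-1)\psi$ for some $\psi\in\mathcal S^{T_0}$. By Lemma 1(b), $\psi$ is locally algebraic. Projecting in (5), we may assume $\psi\in\pi_f\otimes V_k$.

On the other hand, the local zeta integral divided by $L(s,\pi_f)$, evaluated at $s=1/2$, is a $T$-invariant functional that is nonzero on the newvector. Tensor it with the coefficient of $v_0$. The resulting functional kills $(t-1)\psi$ but not $\phi_f$, a contradiction. ∎

## 5. Proof of Theorem A

In this section $p=3$ and $N=1$. Thus $W=1$, $\iota=w$, and $\Gamma$ is dense in $G$. Let $f\in\mathcal N_k(3^\nu)$ be even.

We identify the mod 3 Steinberg representation with $C^\infty(\mathbb P^1(\mathbb Q_3),\mathbb F)/\mathbb F$. As a representation of $B$ it is $C_c^\infty(\mathbb Q_3,\mathbb F)$.

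### Step 1. Every nonzero subrepresentation of $\mathrm{Symb}_1(\mathbb F)$ contains one fixed copy of $\mathrm{St}$.

A $J$-fixed symbol $\phi$ is determined by the $\Gamma_0(3)$-invariant homomorphism $\Phi=\phi(\cdot,1):\Delta\to\mathbb F$. The map $\alpha\mapsto\Phi((\alpha r)-(r))$ is a homomorphism on $\Gamma_0(3)$ that does not depend on $r\in\mathbb P^1(\mathbb Q)$. It therefore kills parabolic elements. Since $u(1)$ and $\bar u(3)$ generate $\Gamma_0(3)/\pm1$, it is zero.

As $\Gamma_0(3)$ has only the cusps $0$ and $\infty$, it follows that $\phi$ is determined by $e(\phi)$. So the space of $J$-fixed symbols has dimension at most one.

A continuous function $F$ on $(\Gamma\cap B)\backslash G$ defines a boundary symbol
$$\partial F\bigl((\alpha\infty)-(\beta\infty),g\bigr)=F(\alpha^{-1}g)-F(\beta^{-1}g)\qquad(\alpha,\beta\in\Gamma).$$
By density of $\Gamma$, the kernel of $\partial$ consists of the constants. So $\partial$ embeds $\mathrm{St}$ in $\mathrm{Symb}_1(\mathbb F)$.

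The vector $s=1_{\mathbb Z_3}\in\mathrm{St}$ is fixed by $J$ and $T_0$. Hence it spans the $J$-fixed symbols, and $e(s)\ne0$. Every nonzero subrepresentation has a nonzero $J$-fixed vector, so it contains $\mathrm{St}$.

### Step 2. The form $f$ is not ordinary.

Suppose $f$ is ordinary, with $\delta$ as in Lemma 2. By Lemma 3, its normalized ordinary vector reduces to a nonzero multiple of $s$. So $\delta(-1)=1$.

Let $\delta'$ agree with $\delta$ on $\mathbb Z_3^\times$ and satisfy $\delta'(3)=1$. Then $F_{\delta'}$ is left invariant under $\Gamma\cap B$. Thus $\partial F_{\delta'}\in\mathrm{Eis}$ is a second, linearly independent ordinary vector of type $\delta$. This contradicts Lemma 3 and Step 1.

Put $\Pi=\Pi_f$, with unit ball $\Pi\cap\mathcal S^\circ$. Then $\bar\Pi$ embeds in $\mathrm{Symb}_1(\mathbb F)$, so its socle is $\mathrm{St}$. By Lemma 2 and (F3),
$$\bar\Pi^{ss}=I(1)^{ss}\oplus I(\omega)^{ss}=\mathrm{St}\oplus1\oplus(\mathrm{St}\otimes\omega)\oplus\omega.\tag{8}$$

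### Step 3. The socle of $\bar\Pi/\mathrm{St}$ is the trivial representation.

Otherwise there is a subrepresentation $\tau\supset\mathrm{St}$ with $\tau/\mathrm{St}$ isomorphic to $\mathrm{St}\otimes\omega$ or $\omega$. In each case we find a $J$-fixed vector of $\tau$ outside $\mathrm{St}$, contradicting Step 1. Call a vector *odd* if $d(-1)$ negates it.

*Suppose $\tau/\mathrm{St}=\mathrm{St}\otimes\omega$.* The vector $1_{\mathbb Z_3}$ of the quotient is odd, and it is fixed by $J$ and $\mathbf U$. Since $u(1)-1$ is surjective on $C_c^\infty(\mathbb Q_3,\mathbb F)$, it has a $U_0$-fixed lift $v$, which we may take to be odd.

Then $h=(\gamma-1)v$ is an odd, finitely supported function on $\mathbb Q_3/\mathbb Z_3$. We have $\mathbf U1_{a+\mathbb Z_3}=1_{3a+\mathbb Z_3}$. So for large $m$, the function $\mathbf U^mh$ is odd and a multiple of $1_{\mathbb Z_3}$, hence zero. Thus $\mathbf U^mv$ is fixed by $B\cap J$, and (6) supplies the required vector.

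*Suppose $\tau/\mathrm{St}=\omega$.* Take an odd vector $v\in\tau\setminus\mathrm{St}$. Odd functions in $C_c^\infty(\mathbb Q_3,\mathbb F)$ vanish near 0, so $\gamma-1$ is surjective on them. We may therefore assume $\gamma v=v$.

The odd $\gamma$-fixed functions have the basis $t^j\theta$ for $j\in\mathbb Z$, where $\theta=\omega\cdot1_{\mathbb Z_3^\times}$. Changing $v$ by such a function, we may assume $(t-1)v\in\mathbb F\theta$.

Now $\theta$ is $K_1$-fixed. Apply (2) to $v$ with $m$ large. The first expression shows that $v$ is fixed by $U_0$. The second shows that it is fixed by $\bar u(3\mathbb Z_3)$. So $v$ is $J$-fixed.

### Step 4. $\bar\Pi$ has no nonzero functional invariant under $\widetilde\Xi=\Xi\rtimes\langle w\rangle$.

The character $\omega$ has no such functional, since $\omega(-1)=-1$. Nor do $\mathrm{St}$ and $\mathrm{St}\otimes\omega$. Indeed, $\gamma-1$ is surjective on their subspace $C_c^\infty(\mathbb Q_3^\times,\mathbb F)$, and $w$ acts by $-1$ on the one-dimensional quotient.

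Suppose $\lambda\ne0$ is an invariant functional on $\bar\Pi$. By (8) and Step 3, it factors through $\bar\Pi/\mathrm{St}$ and is nonzero on the trivial subrepresentation. It is $T$-invariant by smoothness.

Take $\kappa\subset\bar\Pi/\mathrm{St}$ of length two. By Step 3 it is a nonsplit extension of $\omega$ or $\mathrm{St}\otimes\omega$ by $1$. The first case is impossible, because finite-dimensional smooth representations factor through the 2-group $G/G^+$.

So $\kappa/1=\mathrm{St}\otimes\omega$. Restrict $\lambda$ to $\kappa$ and put $\mu_x=(u(x)-1)\lambda$. This is a functional on $\mathrm{St}\otimes\omega$, that is, an $\mathbb F$-valued measure on $\mathbb Q_3$. For $a\in\mathbb Q_3^\times$ and integers $m\ge1$,
$$d(a)\mu_x=\mu_{ax},\qquad\mu_{mx}=\sum_{i=0}^{m-1}u(ix)\mu_x.\tag{9}$$
Put
$$h(X)=X^{-1}\int_{\mathbb Z_3}(1+X)^y\,d\mu_1(y)\in\mathbb F((X)).$$
For a positive integer $a$ prime to 3, the two formulas for $\mu_a$ in (9) give
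$$\omega(a)\,h\bigl((1+X)^a-1\bigr)=h(X).$$

Taking $a=4$, we see that $h$ is fixed by a continuous automorphism of infinite order. Since $\mathbb F((X))$ is finite over every closed subfield containing a nonconstant element, $h$ is constant. Taking $a=2$ then gives $h=0$.

Thus $\mu_1$ vanishes on $\mathbb Z_3$. By (9), $\mu_{3^{-n}}$ vanishes on $3^{-n}\mathbb Z_3$, and hence so does $\mu_1$. Therefore $\mu_1=0$, and then $\mu_x=0$ for all $x$.

Now $\lambda|_\kappa$ is invariant under $B$ and $w$, hence under $G$. It splits $\kappa$, a contradiction.

### Step 5. $H^1(\widetilde\Xi,\bar\Pi)$ is one-dimensional.

The group $\widetilde\Xi$ contains $\langle t,\gamma\rangle\cong\mathbb Z^2$ with index 4 and acts on it by $\pm1$. So for any $\mathbb Z_3[\widetilde\Xi]$-module $V$,
$$H^i(\widetilde\Xi,V)=H^i(\Xi,V)^{w=1},\qquad H^2(\widetilde\Xi,V)=V_{\widetilde\Xi},$$
and the cohomology vanishes above degree two.

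For $V=\bar\Pi$, Step 4 gives $H^2=0$. Also $H^0=0$, by Lemma 1(a) and Step 1. It remains to compute $h^1-h^0-h^2$, which is additive in exact sequences.

Let $\eta\in\{1,\omega\}$. Evaluation at $0$ and $\infty$ gives
$$0\to C_c^\infty(\mathbb Q_3^\times,\mathbb F)\otimes\eta\to I(\eta)\to\mathrm{Ind}_\Xi^{\widetilde\Xi}\eta\to0.$$
The last term has Euler characteristic zero, by Shapiro's lemma. By (4), the $\Xi$-cohomology of the first term is the line spanned by $[\eta\cdot1_{\mathbb Z_3^\times}]$.

The element $w$ acts on $\mathbb P^1$ by $y\mapsto-1/y$. So by (7) it acts on this line by $-\eta(-1)$. Hence $I(1)$ contributes 0 and $I(\omega)$ contributes 1. The claim follows from (8).

### Step 6. Conclusion.

Since $\bar\Pi_{\widetilde\Xi}=0$ and $\Pi^\circ$ is complete, successive approximation gives $H^2(\widetilde\Xi,\Pi^\circ)=0$. Hence
$$H^1(\widetilde\Xi,\Pi^\circ)/\varpi\cong H^1(\widetilde\Xi,\bar\Pi)\cong\mathbb F.$$
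Let $c$ lift a generator. Successive approximation of cocycles shows that $c$ generates $H^1(\widetilde\Xi,\Pi^\circ)$.

The functional $\mathbf e$ is nonzero on $H^1(\widetilde\Xi,\bar\Pi)$, because it sends $\frac12(1+w)[s]$ to $e(s)\ne0$. So $\mathbf e(c)$ is a unit.

By Proposition 4(b) and (c), the class $c_f$ is a nonzero element of $H^1(\widetilde\Xi,\Pi)=Ec$. Thus $\mathbf e(c_f)\neq0$, and $L(1/2,f)\ne0$ by Proposition 4(a). ∎

## 6. Torsion Iwasawa modules

From now on $p$ is arbitrary and $p\nmid N$. Call a finitely generated $\Lambda$-module *torsion* if it is torsion over the domain $\mathcal O[[K_2]]$.

Part (a) of the next lemma is essentially due to Harris [Ha], and part (b) is due to Fu [Fu]. We give proofs, following Fu for (b), in order to cover all $p$ and $n$.

**Lemma 5.** Let $P$ be torsion and $n\ge2$. Then

(a) $\dim\mathrm{Hom}_{K_n}(P,V_k)\ll_Pkp^{2n}$;

(b) $\dim\mathrm{Hom}_{K_n}(P,V_k)\ll_{P,n}1$.

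*Proof.* (a) By Frobenius reciprocity, it suffices to bound the kernel of a fixed nonzero $\lambda\in\mathcal O[[K_2]]$ on $\mathrm{Ind}_{K_n}^{K_2}V_k$. After scaling, we may assume that its reduction $\bar\lambda$ is nonzero.

The induced representation has a lattice with reduction $\mathbb F[K_2/K_n]^{k-1}$. Put $m=p^{n-2}$. By (1), the cokernel of $\bar\lambda$ on $\mathbb F[K_2/K_n]$ has dimension at most
$$\dim\mathbb F[X_1,X_2,X_3]/(X_1^m,X_2^m,X_3^m,\operatorname{gr}\bar\lambda)\le m^2\deg\operatorname{gr}\bar\lambda.$$
The inequality follows by considering a leading monomial. This proves (a).

(b) It suffices to bound the kernel of a fixed nonzero $\lambda\in\mathcal O[[K_n]]$ on $V_k$.

Let $\mathcal U$ be the enveloping algebra of $\mathfrak{pgl}_2(\mathcal O)$. Its standard generators satisfy $[h,x]=x$, $[h,y]=-y$ and $[x,y]=2h$. The central element $\Omega=yx+h^2+h$ acts on $V_k$ by $\frac k2(\frac k2-1)$. As a module over $\mathcal O[\Omega]$, the algebra $\mathcal U$ is free on the monomials $\beta$ of the form $h^ax^b$ or $h^ay^{b+1}$.

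In the power series for $\lambda$, substitute $\exp(p^ny)$, $\exp(p^nh)$, $\exp(p^nx)$ for $g_1,g_2,g_3$. This gives an element
$$\lambda'=\sum_\beta z_\beta(\Omega)\beta,\qquad z_\beta\in\mathcal O\langle\Omega\rangle,\quad z_\beta\to0,$$
of the $p$-adic completion of $\mathcal U$, which acts on every $V_k$ as $\lambda$ does. It is nonzero, because the matrix coefficients of the $V_k$ span a dense subspace of the continuous functions on $K_n$.

If all the $z_\beta$ vanish at some $c\in\mathbb Z_p$, divide $\lambda'$ by $\Omega-c$. This changes the kernel on $V_k$ for at most one $k$. The process terminates by Weierstrass preparation. By compactness, we may then assume that $\max_\beta|z_\beta(c)|$ is bounded below by a positive constant for $c\in\mathbb Z_p$.

Specialize $\Omega$ to $c$, rescale to norm one, and reduce modulo $\varpi$. We obtain a nonzero element $\bar\lambda_c$ of $\bar{\mathcal U}_c=\mathcal U/(\varpi,\Omega-c)$. Since $z_\beta\to0$, its degree is at most some $D$ independent of $c$.

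The ring $\bar{\mathcal U}_c$ is a domain, since its graded ring is $\mathbb F[x,y,h]/(xy+h^2)$. Its elements of degree at most $m$ form a space of dimension $(m+1)^2$.

Take $c=\frac k2(\frac k2-1)$, and let $\mathcal U_k$ be the image of $\mathcal U$ in $\mathrm{End}(V_k)$. It is a full lattice. It is spanned by elements of degree at most $3k$, because $x$, $y$ and $h$ satisfy monic integral equations of degree $k-1$ on $V_k$. So for large $k$,
$$(k-1)\dim\ker(\lambda|V_k)\le\dim_{\mathbb F}\frac{\mathcal U_k/\varpi}{(\mathcal U_k/\varpi)\bar\lambda_c}\le(3k+1)^2-(3k+1-D)^2\ll k.$$
This proves (b). ∎

Let $\mathcal Q$ be the localization of $\Lambda$ at the nonzero elements of $\mathcal O[[K_2]]$. It is finite-dimensional over a division ring, hence Artinian.

The group $K$ has no nontrivial finite normal subgroup. So $\mathbb F[[K]]$ is a prime ring, by Ardakov–Brown [AB, Theorems A and 9.2]. Hence $\Lambda$ and $\mathcal Q$ are prime, and $\mathcal Q$ is simple.

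**Lemma 6.** If a finitely generated $\Lambda$-module $P$ is not torsion, then $\dim\mathrm{Hom}_K(P,V_k)\to\infty$ as $k\to\infty$ through even integers.

*Proof.* Since $\mathcal Q$ is simple Artinian, it is a quotient of $\mathcal Q\otimes_\Lambda P^r$ for some $r$. Clearing denominators on the right gives a map $P^r\to\Lambda$ with torsion cokernel. Lemma 5(b) then gives
$$r\dim\mathrm{Hom}_K(P,V_k)\ge k-1-O(1).\qquad∎$$

## 7. Non-vanishing in families

Put $Y=H_1(\Xi,M)[1/p]$. Write $Y=Y^+\oplus Y^-$ for its decomposition under $\iota$.

**Lemma 7.** $Y$ is finitely generated over $A[1/p]$.

*Proof.* We first show that $H_i(\Xi,\pi^\vee)$ is finite for every $i$ and every irreducible admissible mod $p$ representation $\pi$. We may assume that $\pi$ is absolutely irreducible.

For characters this is clear. A principal series or twisted Steinberg representation contains $C_c^\infty(T,\mathbb F)$ with finite codimension, so (4) applies. For supersingular $\pi$, Lemma 1(a) shows that $t-1$ is surjective on $\pi^\vee$. Hence
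$$H_i(\Xi,\pi^\vee)=H_{i-1}\bigl(\Xi_0,(\pi^\vee)^{t=1}\bigr),$$
which is finite by (F4).

Let $z_1,\dots,z_r$ generate the radical of $R$. We prove the following by descending induction on $j$: if $M'$ is a subquotient of $M$ killed by $z_1,\dots,z_j$, then every $H_i(\Xi,M')$ is finitely generated over $R$.

For $j=r$, the module $M'$ has finite length by (F1), so the claim holds. For the inductive step put $z=z_{j+1}$, and factor multiplication by $z$ as $M'\to zM'\to M'$. The two long exact sequences show that $H_i(\Xi,M')/z$ is an extension of a submodule of $H_i(\Xi,M'/z)$ by a subquotient of $H_{i-1}(\Xi,M'[z])$. So it is finitely generated. The topological Nakayama lemma, applied to the compact module $H_i(\Xi,M')$, completes the step.

The case $j=0$ proves the lemma. ∎

For a finitely generated $A[1/p]$-module $P$, write $P(f)=P\otimes_{A,x_f}\bar{\mathbb Q}_p$. By Nakayama's lemma, $P(f)\ne0$ exactly when $x_f$ kills $\mathrm{Ann}_AP$.

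By (3) and Lemma 7, $Y(f)$ is dual to $H^1(\Xi,\mathcal S)[x_f]$, compatibly with $\iota$. So Proposition 4 gives
$$Y^{\epsilon_f}(f)\ne0\quad\text{for every }f\in\mathcal N_k(Np^\nu).\tag{10}$$

**Lemma 8.** If $f$ is not ordinary, then $\dim Y(f)\le2$.

*Proof.* By Lemmas 1(a) and 2, $\Pi_f^{t=1}=0$. So $M(\Pi_f)/(t-1)$ is finite. Therefore $H_1(\Xi,M(\Pi_f))[1/p]$ is the space of $\Xi_0$-coinvariants of $M(\Pi_f)^{t=1}[1/p]$. By (F4) and (3), $\dim H^1(\Xi,\Pi_f)=2$.

It remains to show that every $c\in H^1(\Xi,\mathcal S)[x_f]$ comes from $H^1(\Xi,\Pi_f)$. Generators of $\ker x_f$ define an exact sequence of Banach representations
$$0\to\mathcal S/\Pi_f\to\mathcal S^r\to\mathcal C\to0.$$
The class $c$ maps to zero in $H^1(\Xi,\mathcal S^r)$. So its image in $H^1(\Xi,\mathcal S/\Pi_f)$ comes from $\mathcal C^\Xi\subset\mathcal C^{G^+}$.

The space $\mathcal C^{G^+}$ is a finite sum of characters of $G$. By (F2), $R$ acts on none of them through $x_f$. Hence some $z\in R[1/p]$ with $x_f(z)=1$ kills this space. Thus $c=zc$ maps to zero in $H^1(\Xi,\mathcal S/\Pi_f)$, as required. ∎

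**Proposition 9.** Suppose $\sup_k|\mathcal Z_k(N)|<\infty$. Then there is $a\in A$ such that $M/aM$ is torsion and
$$x_f(a)=0\quad\text{for all }k,\ \text{all }\nu,\ \text{and all }f\in\mathcal Z_k(Np^\nu).$$

*Proof.* The element $e\in M^{t=1}=H_1(\langle t\rangle,M)$ defines a class in $Y$. Up to sign, pairing with this class is the functional $\mathbf e$. Let $y\in Y^+$ be its plus component, and put
$$P=Y^+/A[1/p]\,y,\qquad\mathfrak a=\mathrm{Ann}_AP.$$
If $f\in\mathcal Z_k(Np^\nu)$, then by Proposition 4 the class $c_f$ gives a nonzero functional on $P(f)$. So $x_f(\mathfrak a)=0$. We must find $a\in\mathfrak a$ with $M/aM$ torsion.

Decompose $\mathcal Q\otimes_\Lambda M$ into finitely many summands, each indecomposable under the commuting actions of $\mathcal Q$ and $A$. By Fitting's lemma, each element of $A$ is nilpotent or invertible on the $i$-th summand. The nilpotent ones form a prime ideal $\mathfrak q_i$.

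If $a$ lies in no $\mathfrak q_i$, then $M/aM$ is torsion. By prime avoidance, it suffices to prove $\mathfrak a\not\subset\mathfrak q_i$ for each $i$.

Fix $i$, and let $M_i$ be the image of $M$ in the $i$-th summand. Since $V_k$ is self-dual,
$$\mathrm{Hom}_K(M_i,V_k)\subset\mathrm{Hom}_K(M,V_k)=\mathrm{Hom}_K(V_k,\mathcal S).$$
By (5), the right side is the sum of an Eisenstein part of bounded dimension and one line for each $f\in\mathcal N_k(N)$. The left side is $A$-stable, so it is the sum of some of these lines and a subspace of the Eisenstein part.

Let $\mathcal F_k$ be the set of forms whose lines occur. It has four properties.

1. $|\mathcal F_k|\to\infty$, by Lemma 6.
2. $x_f(\mathfrak q_i)=0$ for all $f\in\mathcal F_k$.
3. For fixed $b\in A\setminus\mathfrak q_i$, the number of $f\in\mathcal F_k$ with $x_f(b)=0$ is bounded. This is Lemma 5(b) for the torsion module $M_i/bM_i$.
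4. There is a sign $\eta$, independent of $k$, such that $\epsilon_f=(-1)^{k/2}\eta$ for all $f\in\mathcal F_k$. Indeed, $W\equiv\pm1\pmod{\mathfrak q_i}$, and $x_f(W)$ is the Fricke eigenvalue of $f$.

First take $k$ large with $(-1)^{k/2}\eta=-1$. By (10), each $b\in\mathrm{Ann}_AY^-$ satisfies $x_f(b)=0$ for all $f\in\mathcal F_k$. Properties 1 and 3 force
$$\mathrm{Ann}_AY^-\subset\mathfrak q_i.\tag{11}$$

Now take $k$ large with $(-1)^{k/2}\eta=+1$. By property 1, Lemma 3 and the hypothesis, there is a non-ordinary $g\in\mathcal F_k$ with $L(1/2,g)\ne0$.

By (11) and property 2, $Y^-(g)\ne0$. Lemma 8 then gives $\dim Y^+(g)\le1$. The image of $y$ in $Y^+(g)$ is nonzero, because $\mathbf e(c_g)\ne0$. Hence $P(g)=0$, so $x_g(\mathfrak a)\neq0$. By property 2, $\mathfrak a\not\subset\mathfrak q_i$. ∎

## 8. Proofs of Theorems B and C

Suppose Theorem B holds for $q=N$. Let $p\nmid N$, and take $a$ from Proposition 9. For $f\in\mathcal Z_k(Np^\nu)$, the summand $\pi_f\otimes V_k$ of (5) is killed by $a$. Hence
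$$\sum_{f\in\mathcal Z_k(Np^\nu)}\dim\pi_f^{K_n}\le\dim\mathrm{Hom}_{K_n}(M/aM,V_k).\tag{12}$$

Take $n=\max(2,\lceil\nu/2\rceil)$. We claim that $\dim\pi_f^{K_n}\ge\varphi(p^n)$.

Let $v$ be the newvector. It is fixed by $K_0(p^{2n})$, so $t^nv$ is fixed by $K_n$. Since $K_n$ is normal in $K$, the vectors $u(b)t^nv$ with $b\in\mathbb Z_p$ are also $K_n$-fixed.

Use the Kirillov model for an additive character $\psi$ of conductor $\mathbb Z_p$, with $v=1$ on $\mathbb Z_p^\times$. For $y\in\mathbb Z_p^\times$, the value of $u(b)t^nv$ at $p^{-n}y$ is $\psi(p^{-n}by)$. These functions of $y$ span a space of dimension $\varphi(p^n)$, which proves the claim.

Thus (12) gives
$$\varphi(p^n)\,|\mathcal Z_k(Np^\nu)|\le\dim\mathrm{Hom}_{K_n}(M/aM,V_k).\tag{13}$$

For fixed $\nu$, Lemma 5(b) bounds the right side independently of $k$. So Theorem B for $N$ implies Theorem B for $Np^\nu$. Theorem A gives the case $q=1$. Induction on the number of prime divisors of $q$ proves Theorem B.

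Consequently (13) holds for every $N$ and every $p\nmid N$, with $a$ depending only on $N$ and $p$. Lemma 5(a) now gives
$$|\mathcal Z_k(Np^\nu)|\ll_{N,p}kp^{n}\ll_pkp^{\nu/2}.$$
This is Theorem C. ∎

## References

[AB] K. Ardakov, K. A. Brown, *Primeness, semiprimeness and localisation in Iwasawa algebras*, Trans. AMS 359 (2007).

[AS] A. Ash, G. Stevens, *Modular forms in characteristic $\ell$ and special values of their $L$-functions*, Duke Math. J. 53 (1986).

[Be] L. Berger, *Représentations modulaires de $\mathrm{GL}_2(\mathbb Q_p)$ et représentations galoisiennes de dimension 2*, Astérisque 330 (2010); arXiv:math/0510090.

[BF1] O. Balkanova, D. Frolenkov, *Non-vanishing of automorphic $L$-functions of prime power level*, arXiv:1605.02434.

[BF2] O. Balkanova, D. Frolenkov, *Moments of $L$-functions and the Liouville–Green method*, J. Eur. Math. Soc. 23 (2021).

[BKNO] A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, *A local sign decomposition for symplectic self-dual Galois representations of rank two*, arXiv:2508.17776.

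[Br] A. Brumer, *The rank of $J_0(N)$*, Astérisque 228 (1995).

[CC] F. Cherbonnier, P. Colmez, *Théorie d'Iwasawa des représentations $p$-adiques d'un corps local*, J. AMS 12 (1999).

[CDP] P. Colmez, G. Dospinescu, V. Paškūnas, *The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$*, Camb. J. Math. 2 (2014); arXiv:1310.2235.

[CE] F. Calegari, M. Emerton, *Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms*, Ann. of Math. 170 (2009).

[CF] J. B. Conrey, D. W. Farmer, *Hecke operators and the nonvanishing of $L$-functions*, in Topics in Number Theory, Kluwer, 1999.

[CLM] V. Chandee, X. Li, M. B. Milinovich, *One-level densities of large even and odd orthogonal families of automorphic $L$-functions*, arXiv:2605.17012.

[Co] P. Colmez, *Représentations de $\mathrm{GL}_2(\mathbb Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).

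[CW] P. Colmez, S. Wang, *Une factorisation de la cohomologie complétée et du système de Beilinson–Kato*, arXiv:2104.09200.

[DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-$p$ groups*, 2nd ed., Cambridge, 1999.

[E1] M. Emerton, *$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups*, Duke Math. J. 130 (2005).

[E2] M. Emerton, *A local-global compatibility conjecture in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\mathbb Q}$*, Pure Appl. Math. Q. 2 (2006).

[Fu] W. Fu, *Sharp bounds for multiplicities of Bianchi modular forms*, Ann. of Math. 200 (2024); arXiv:2201.11190.

[Ha] M. Harris, *$p$-adic representations arising from descent on abelian varieties*, Compositio Math. 39 (1979); correction, 121 (2000).

[ILS] H. Iwaniec, W. Luo, P. Sarnak, *Low lying zeros of families of $L$-functions*, Publ. Math. IHÉS 91 (2000).

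[IS] H. Iwaniec, P. Sarnak, *The non-vanishing of central values of automorphic $L$-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000).

[Lu] W. Luo, *Nonvanishing of the central $L$-values with large weight*, Adv. Math. 285 (2015).

[Ma] K. Martin, *Root number bias for newforms*, Proc. AMS 151 (2023).

[PT] V. Paškūnas, S.-N. Tung, *Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\mathbb Q_p)$*, Forum Math. Sigma 9 (2021); arXiv:2104.08948.

[Ro] D. Rouymi, *Mollification et non annulation de fonctions $L$ automorphes en niveau primaire*, J. Number Theory 132 (2012).
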